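\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\Ade}{\mathbb A}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Scal}{\mathcal S}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sym}{\operatorname{Sym}}
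\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\nr}{\operatorname{N}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\disc}{\operatorname{disc}}

\title{Ramification and polynomial growth of Hecke fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k\ge4$ be even and let $p\equiv1\pmod 4$ be a large prime. We prove that a positive proportion of the Hilbert newforms over $\QQ(\sqrt p)$ of parallel weight $k$, trivial character and prime level $(\sqrt p)$ have Hecke fields of degree at least a fixed power of $p$. The proportion can be taken to tend to $1$ with $k$. We exclude a sparse set of primes $p$, which is finite by the recently announced quasi-Riemann hypothesis. The main point is that congruences with ordinary forms of non-parallel weight force $p$ to ramify in the Hecke fields. By the integrality of Hecke eigenvalues and a large sieve, so much ramification is possible only in fields of large degree.
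\end{abstract}

\maketitle

\section{Introduction}

Maeda's conjecture and its variants predict that the Hecke field of a typical newform has degree comparable to the dimension of the space containing it. Very little of this is known. Serre \cite{Serre} showed that the degrees are unbounded as the level $N$ grows. Royer \cite{Royer} and Murty and Sinha \cite{MS} gave the lower bound $\sqrt{\log\log N}$, which Bettin, Perret-Gentil and Radziwi\l\l\ \cite{BPR} improved to $\log\log N$ (see also \cite{LS}). Eisenstein congruences produce a form of degree $\gg\log N$ at many prime levels \cite{BM}. Serre's method was carried over to other groups by Shin and Templier \cite{ST} and by Sakugawa and Sugiyama \cite{SS}. The latter authors obtained the bound $\sqrt{\log\log N}$ for Hilbert and Siegel modular forms.

Larger degrees are easy to find when local data force a large subfield. For instance, a high power of a prime in the level forces a real cyclotomic subfield \cite{Brumer}. The essential case is therefore that of squarefree level, trivial character and even parallel weight, where the weight and the local types are defined over $\QQ$. We know of no published bound in this case that exceeds a constant multiple of $\log N$. In this paper we obtain a power of the level for such a family.

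\subsection{Growth of Hecke fields of Hilbert modular forms}

Let $p\equiv1\pmod4$ be a prime, $F=\QQ(\sqrt p)$ and $\gp=(\sqrt p)$. For an even integer $k\ge4$, let $\Pi_k(p)$ be the set of cuspidal automorphic representations of $\PGL_2(\Ade_F)$ of weight $(k,k)$ and conductor $\gp$. It has $\asymp_k p^{5/2}$ elements. We write $\QQ(\pi)$ for the Hecke field of $\pi$, and put
\[
\kappa_k=\frac{(k-2)(k-3)}{(k-1)^2}.
\]

\begin{thm}\label{main}
There is a set $\Ecal$ of primes, with $O(x^{1/2})$ elements up to $x$, which has the following property. For every even $k\ge4$ and every $c>0$,
\[
\liminf_{\substack{p\to\infty\\ p\equiv1\,(4),\ p\notin\Ecal}}
\frac{\#\{\pi\in\Pi_k(p)\mid [\QQ(\pi):\QQ]>p^{c}\}}{\#\Pi_k(p)}
\ \ge\ \kappa_k-3\cdot10^4\,kc .
\]
If no Dirichlet $L$-function vanishes in $\operatorname{Re}(s)>7/8$, then $\Ecal$ is finite.
\end{thm}

This zero-free half-plane is the main theorem of the preprint \cite{QRH} (see also \cite{Liu}). Granting it, Theorem \ref{main} holds with $\Ecal$ empty. We use it for nothing else. Since $\kappa_k\ge2/9$, we have the following.

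\begin{cor}
Let $k\ge4$ be even. For all large $p\equiv1\pmod4$ outside $\Ecal$, more than $19\%$ of the $\pi\in\Pi_k(p)$ satisfy
$[\QQ(\pi):\QQ]>p^{1/(10^6k)}$.
\end{cor}

We have not optimized the exponent. Note that the base field varies with the level. The corresponding question over $\QQ$ is not settled here (see Remark \ref{limits}).

\subsection{Ramification of Hecke fields}

Fix an isomorphism $\CC\cong\overline\QQ_p$. We say that $\pi$ has \emph{ramified coefficients} if the closure of $\QQ(\pi)$ in $\overline\QQ_p$ is ramified over $\QQ_p$. The Hecke eigenvalues of $\pi$ away from $\gp$ reduce to a system of eigenvalues in $\overline\FF_p$, the \emph{residual system} of $\pi$.

\begin{thm}\label{ram}
Let $k\ge4$ be even and $p\equiv1\pmod4$. There is a set $\Mcal$ of $O_k(p^{3/2})$ residual systems such that at least $(\kappa_k+O_k(1/p))\,\#\Pi_k(p)$ elements of $\Pi_k(p)$ have ramified coefficients or have residual system in $\Mcal$.
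\end{thm}

Ramification caused by square factors of the level is studied in \cite{Brumer} and \cite{FG}. At prime level $p$ and weight at least $4$, Calegari and Stein \cite{CS} observed congruences modulo $p$ between elliptic newforms of opposite Atkin--Lehner signs (see also \cite{CG}). Such forms are never Galois conjugate, so these congruences say nothing about the discriminant of a single Hecke field.

Theorem \ref{ram} has a different source. In non-parallel weight, $\sqrt p$ lies in the Hecke field. For ordinary forms it is already visible in the Hecke eigenvalues modulo $p=(\sqrt p)^2$. Most forms in $\Pi_k(p)$ have Serre weights of dimension close to $p$, and these weights are automatically ordinary. A computation modulo $p$ then carries the term in $\sqrt p$ over to parallel weight, where it is multiplied by an operator of Gaudin type.

To deduce Theorem \ref{main}, we show that the root discriminant of most small Hecke fields is bounded by a power of the degree and of $\log p$. Here we follow the method of Linnik and of Duke and Kowalski \cite{DK} to separate forms by very small primes, and we use the tensor power trick for nearly orthogonal vectors (cf.\ \cite{Alon}). The set $\Mcal$ is handled by the $p$-adic determinant method \cite{BP}, \cite{HB}; compare \cite{CE}.

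\subsection{Organization of this paper}
Theorem \ref{ram} is proved in \S\ref{sec2}. Section \ref{sec3} contains the estimates for discriminants and congruences, followed by the proof of Theorem \ref{main}.

\subsection{Notation}
Throughout, $k$ is fixed, $n=k-2$, and $p$ is sufficiently large in terms of $k$. Implied constants may depend on $k$. The valuation $v_p$ on $\overline\QQ_p$ satisfies $v_p(p)=1$. For a prime ideal $\gq\ne\gp$, let $\lambda_\gq(\pi)$ be the sum of the unitarily normalized Satake parameters of $\pi$ at $\gq$. For $\pi$ on $\PGL_2$ we put $t_\gq(\pi)=\nr(\gq)^{1/2}\lambda_\gq(\pi)$. These numbers generate $\QQ(\pi)$.

\section{Ramification of Hecke fields}\label{sec2}

\subsection{Quaternionic setting}

Put $L=F_\gp$, $\varpi=\sqrt p$ and $\Ocal=\ZZ_p[\varpi]$. Then
\[
A:=\Ocal/p=\FF_p[\eps],\qquad \eps^2=0,
\]
where $\eps$ is the image of $\varpi$. Let $K=\PGL_2(\Ocal)$, and let $I\subset K$ consist of the elements that are upper triangular modulo $\varpi$. The involution
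$w=\left[\begin{smallmatrix}0&1\\ \varpi&0\end{smallmatrix}\right]\in\PGL_2(L)$ normalizes $I$.

Let $G$ be the group of units modulo the center of the quaternion algebra over $F$ ramified exactly at the two real places. Put
$\mathcal X=G(F)\backslash G(\Ade_{F,\mathrm{fin}})/\prod_{v\ne\gp}\PGL_2(\Ocal_{F,v})$.
For $C\in\{K,I\}$ and a finitely generated $\Ocal$-module $W$ with a continuous action of $C$, set
\[
S_C(W)=\{\varphi:\mathcal X\to W\mid \varphi(xg)=g^{-1}\varphi(x)\ \text{for } g\in C\}.
\]
The polynomial ring $\TT=\ZZ_p[T_\gq\mid\gq\ne\gp]$ acts on $S_C(W)$ by Hecke operators. Its image is finite over $\ZZ_p$, so $S_C(W)$ is the direct sum of its localizations $S_C(W)_\gm$ at maximal ideals.

We have $S_K(W)=\bigoplus_{x\in\mathcal X/K}W^{\Gamma_x}$, where the stabilizers $\Gamma_x$ are finite subgroups of $G(F)\subset\operatorname{SO}(3)$. An element of order $r$ in $G(F)$ satisfies $2\cos(2\pi/r)\in F$. Hence $r\in\{1,2,3,4,6\}$ and $\#\Gamma_x$ divides $24$. It follows that $S_K$ is exact, and so is $S_I=S_K\circ\Ind$, where $\Ind=\Ind_I^K$. Eichler's mass formula gives
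\[
\mu:=\sum_{x\in\mathcal X/K}(\#\Gamma_x)^{-1}\asymp\#(\mathcal X/K)\asymp p^{3/2}.
\]

For even $m\ge0$, let $V_m=\Sym^m(\Ocal^2)\otimes\det^{-m/2}$. This is a $K$-stable lattice in a representation of $\PGL_2(L)$. Let $V_m'$ be the same lattice with $g$ acting through its conjugate under $\operatorname{Gal}(L/\QQ_p)$. Let $\eta$ be a ramified quadratic character of $L^\times$, which we also view as a character of $\PGL_2(L)$ through $\det$. For $(m_1,m_2)\ne(0,0)$ and $\eta'\in\{1,\eta\}$, the Jacquet--Langlands correspondence gives
\begin{equation}\label{JL}
S_C(V_{m_1}\otimes V'_{m_2}\otimes\eta')\otimes_\Ocal\overline\QQ_p\cong\bigoplus_\pi(\pi_\gp\otimes\eta')^C .
\end{equation}
Here $\pi$ runs over the cuspidal representations of $\PGL_2(\Ade_F)$ of weight $(m_1+2,m_2+2)$ that are unramified outside $\gp$, and $T_\gq$ acts on the summand of $\pi$ by $t_\gq(\pi)$. Put
\[
U=V_n\otimes V_n'.
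\]
Each element of $\Pi_k(p)$ occurs once in $S_I(U)$. The other representations that occur are those in $S_K(U)$, each twice.

We next introduce the Serre weights. Let $\bar G=\PGL_2(\FF_p)$ and let $\bar B$ be its upper triangular subgroup. Let $\chi$ be the character $\left[\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right]\mapsto a/d$ of $\bar B$, inflated to $I$. For $0\le j\le n+1$, put
\[
\sigma_j=\Sym^{p-1-2j}(\FF_p^2)\otimes{\det}^{j},\qquad
\tau_j=\Sym^{2j}(\FF_p^2)\otimes{\det}^{-j}.
\]
These are absolutely irreducible and pairwise non-isomorphic. The diagonal torus acts on the lowest vector of $\sigma_j$ by $\chi^j$ and on the highest vector by $\chi^{-j}$. We have the standard exact sequences (cf.\ \cite{AS})
\begin{equation}\label{seq}
\begin{gathered}
0\to\sigma_j\to\Ind\chi^{j}\to\tau_j\to0,\\
0\to\tau_j\to\Ind\chi^{-j}\to\sigma_j\to0 .
\end{gathered}
\end{equation}
The group $\Gamma_x$ embeds in $\bar G$, and the Brauer character of $\Ind\chi^i$ has absolute value at most $2$ away from the identity. Therefore $\dim S_I(\chi^i)=p\mu+O(p^{3/2})$. It follows that
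\begin{equation}\label{dims}
\begin{gathered}
\dim S_K(\tau_j)\ll p^{3/2},\qquad \dim S_K(\sigma_j)=p\mu+O(p^{3/2}),\\
\rank S_K(U)\ll p^{3/2},\qquad \#\Pi_k(p)=(n+1)^2p\mu+O(p^{3/2}).
\end{gathered}
\end{equation}

For a maximal ideal $\gm$ of $\TT$, put
\[
r_j(\gm)=\dim_{\FF_p}S_K(\sigma_j)_\gm,\qquad
J(\gm)=\{0\le j\le n+1\mid r_j(\gm)\ne0\}.
\]
We call $\gm$ \emph{generic} if $S_K(\tau_j)_\gm=0$ for $0\le j\le n+1$. In that case $\dim S_I(\chi^{\pm j})_\gm=r_j(\gm)$ by \eqref{seq}. Define
\[
\nu_0=n,\qquad \nu_1=0,\qquad
\nu_j=\begin{cases}2(n-j)&(2\le j\le n,\ j\text{ even}),\\ 2(n+1-j)&(2\le j\le n,\ j\text{ odd}).\end{cases}
\]
Then $\sum_{j=0}^n\nu_j=n(n-1)$. Theorem \ref{ram} will follow from the next proposition.

\begin{prop}\label{block}
Let $\gm$ be generic. At least $\sum_{j=0}^n\nu_jr_j(\gm)$ elements of $\Pi_k(p)$ occur in $S_I(U)_\gm$ and have ramified coefficients.
\end{prop}

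We prepare two lemmas for its proof.

\subsection{Ordinary forms of non-parallel weight}

For $0\le j\le n+1$, put $\Sigma_j=V_{p-1-2j}\otimes\eta$. Then $\Sigma_j/\varpi=\sigma_j$. Write $\lieg=\mathfrak{sl}_2(\FF_p)$, so that $\PGL_2(A)=(1+\eps\lieg)\rtimes\bar G$. We have $\Sigma_j/p=\sigma_j\otimes A$. On this module $\bar G$ acts through $\sigma_j$, and $1+\eps\xi$ sends $y$ to $y+\eps\,\xi y$ for the usual action of $\xi\in\lieg$ on $\sigma_j$.

\begin{lem}\label{ordinary}
Let $\gm$ be generic and let $a\in\ZZ_p^\times$ have order $p-1$. There is a prime $\gq\ne\gp$ such that, for all $0\le j\le n+1$, the operator $T_\gq$ acts on $S_K(\Sigma_j/p)_\gm$ as the scalar
\[
a^j+a^{2-j}+c_j\eps,\qquad c_j=(j+\tfrac12)(a^j-a^{2-j})\in\FF_p .
\]
We have $c_j\neq0$ for $j\ne1$. The set $J(\gm)$ has at most one element or equals $\{0,2\}$.
\end{lem}

\begin{proof}
Put $m=p-1-2j$. The normalized Hecke operator at $\gp$ on $S_K(\Sigma_j)$ is
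\[
(T\varphi)(x)=\varpi^{m/2}\sum_{g\in K/I}gw\,\varphi(xgw).
\]
Modulo $\varpi$, the endomorphism $\varpi^{m/2}w$ of $\Sigma_j$ sends the lowest monomial to $\pm$ the highest one and kills the other monomials. So, up to sign, $T$ reduces to the composite
\[
S_K(\sigma_j)\to S_I(\chi^j)\to S_I(\chi^{-j})\to S_K(\sigma_j).
\]
The middle map is translation by $w$, and the outer maps come from \eqref{seq}. All three are bijective after localization at the generic ideal $\gm$. Hence $T$ is invertible on $S_K(\Sigma_j)_\gm$. In other words, every $\pi$ occurring there is nearly ordinary of weight $(m+2,2)$.

Let $\rho_\pi$ be the Galois representation attached to such a $\pi$, with cyclotomic determinant and $\operatorname{tr}\rho_\pi(\mathrm{Frob}_\gq)=t_\gq(\pi)$ \cite{Taylor}. Let $\psi:I_L\to\Ocal^\times$ be the Lubin--Tate character of the inertia group. It is surjective, and its product with its conjugate $\bar\psi$ is the cyclotomic character. We use the following known fact: since $\pi$ is nearly ordinary and $\pi_\gp\otimes\eta$ is unramified, the semisimplification of $\rho_\pi|_{I_L}$ is
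\[
\eta(\psi)\psi^{-m/2}\ \oplus\ \eta(\psi)\psi^{m/2}\cdot\psi\bar\psi .
\]
This is due to Hida \cite{Hida}. It also follows from \cite{Skinner} and weak admissibility.

Choose $\gamma\in I_L$ with $\psi(\gamma)=a(1+\varpi)$. We have $\eta(a)=a^{(p-1)/2}$ and $-m/2\equiv j+\frac12\pmod p$. So $\operatorname{tr}\rho_\pi(\gamma)$ is an element $b_j\in\Ocal$ that depends only on $j$, and
\[
b_j\equiv a^j\bigl(1+(j+\tfrac12)\varpi\bigr)+a^{2-j}\bigl(1-(j+\tfrac12)\varpi\bigr)\pmod p .
\]
Only finitely many $\pi$ are involved. By Chebotarev's theorem we can choose $\gq$ so that each $t_\gq(\pi)$ is as close as we wish to the corresponding $b_j$. By \eqref{JL}, $S_K(\Sigma_j)_\gm\otimes\overline\QQ_p$ has a basis of eigenvectors for $\TT$. So a close enough approximation makes $T_\gq-b_j$ divisible by $p$ as an endomorphism of $S_K(\Sigma_j)_\gm$. This proves the first assertion, and the second is clear.

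If $j,j'\in J(\gm)$, then $a^j+a^{2-j}\equiv a^{j'}+a^{2-j'}\pmod p$. The two pairs also have the same product $a^2$. Hence $j'=j$ or $j'=2-j$.
\end{proof}

\subsection{An operator on weight spaces}

Write $U=\bigoplus_{|i|\le n}U_i$, where $\operatorname{diag}(z,1)$ acts on $U_i$ by $z^i$ for $z\in\ZZ_p^\times$. The rank of $U_i$ is $n+1-|i|$. Put $\bar U=U/\varpi$. The symbols $\bar U_i$, $\bar U_{\ge i}$ and $\bar U_{>i}$ have the obvious meanings.

Let $e,f,h$ be the standard basis of $\mathfrak{sl}_2$. An element $\xi\in\mathfrak{sl}_2$ acts on $\Sym^n\otimes\Sym^n$ as $\xi\otimes1+1\otimes\xi$. We also put
\[
\partial(\xi)=\xi\otimes1-1\otimes\xi .
\]
Conjugation sends $\varpi$ to $-\varpi$. Therefore
\begin{equation}\label{action}
1+\eps\xi\ \text{ acts on }\ U/p=\bar U\otimes A\ \text{ as }\ 1+\eps\,\partial(\xi).
\end{equation}

\begin{lem}\label{gaudin}
Let $0\le j\le n$, and let $D_j$ be the endomorphism $\partial(f)e+(j+\frac12)\partial(h)$ of $\bar U_j$. The generalized kernel of $D_j$ has dimension $0$ if $j$ is odd and $1$ if $j$ is even.
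\end{lem}

\begin{proof}
The operator $D_j$ is the reduction of a matrix over $\ZZ[1/2]$ that does not depend on $p$. As $p$ is large, we may work over $\RR$.

Decompose $\Sym^n\otimes\Sym^n=\bigoplus_{l=0}^n\Sym^{2l}$. This sum is orthogonal for the standard inner product, for which $e^*=f$ and $h^*=h$ on each factor. The weight space $h=2j$ has an orthonormal basis $u_l\in\Sym^{2l}$, $j\le l\le n$.

The operator $\partial(h)$ is symmetric. By the Clebsch--Gordan rule it maps $u_l$ into the span of $u_{l-1},u_l,u_{l+1}$. It anticommutes with the exchange of the two factors, which acts on $u_l$ by $(-1)^{l}$. So its matrix is tridiagonal with zero diagonal. Let $\beta_l$ be the entry joining $u_{l-1}$ and $u_l$. In the monomial basis, $\partial(h)$ is diagonal with distinct eigenvalues and all coordinates of $u_n$ are non-zero. Hence $u_n$ is a cyclic vector, and every $\beta_l$ is non-zero.

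The Casimir operator $\Omega=2fe+h+h^2/2$ acts on $u_l$ by $2l(l+1)$. We have
\[
[\Omega,\partial(h)]=4\partial(f)e-4f\partial(e),\qquad
\partial(f)e+f\partial(e)=-\partial(h)(1+h/2).
\]
The second identity holds because the Casimir operators of the two factors are equal. Together they give
\[
D_j=\tfrac18[\Omega,\partial(h)]+\tfrac j2\partial(h).
\]
Thus $D_j$ is tridiagonal with zero diagonal, and its two entries joining $u_{l-1}$ and $u_l$ are $(j\pm l)\beta_l/2$. Their product is negative. The characteristic polynomials of the leading blocks therefore satisfy $P_{r+1}=xP_r+\alpha_rP_{r-1}$ with $\alpha_r>0$, $P_0=1$ and $P_1=x$. So $P_r(0)>0$ for even $r$, while $P_r(0)=0<P_r'(0)$ for odd $r$. The size $n+1-j$ of $D_j$ is odd exactly when $j$ is even.
\end{proof}

\subsection{Proof of Theorem \ref{ram}}

\begin{proof}[Proof of Proposition \ref{block}]
Write $J=J(\gm)$ and $r_j=r_j(\gm)$. By Lemma \ref{ordinary}, we may assume that $J=\{0,2\}$ or that $J=\{j\}$ with $j\le n$ and $j\ne1$. In the remaining cases the asserted bound is $0$. Put
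\[
t=T_\gq-a^j-a^{2-j}\in\TT,
\]
which does not depend on $j\in J$.

Let $M=S_I(U)_\gm$. Since $\bar U=\bigoplus_{l=0}^n\tau_l$, we have $S_K(U)_\gm=0$. So only elements of $\Pi_k(p)$ occur in $M$, each once. Filtering $\bar U$ by weights gives
\begin{equation}\label{rankM}
\rank M=(n+1)r_0+2\sum_{j=1}^n(n+1-j)r_j .
\end{equation}
The eigenvalue of $t$ on $\pi$ lies in the closure of $\QQ(\pi)$. It therefore suffices to show that at least $\sum\nu_jr_j$ eigenvalues of $t$ on $M$ have valuation $1/2$.

\smallskip
\emph{Step 1: the Atkin--Lehner eigenspaces.}
We have $wU_i=\varpi^iU_{-i}$, and hence
\[
\Lambda:=U\cap wU=\bigoplus_{i\ge0}U_i\oplus\bigoplus_{i>0}\varpi^iU_{-i}.
\]
The image of $\Lambda$ in $U/p$ is the $I$-submodule $\Lambda'=(\bar U_{\ge0}\otimes A)\oplus\eps\bar U_{-1}$. Put $M'=S_I(\Lambda')_\gm\subset M/p$. As $1\notin J$,
\begin{equation}\label{length}
\dim_{\FF_p}M'=2\sum_{j\in J}(n+1-j)r_j .
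\end{equation}
The involution $(\mathbf w\varphi)(x)=w\varphi(xw)$ of $M\otimes L$ commutes with $\TT$. Let $M^\pm$ be the intersections of $M$ with its eigenspaces. They are saturated in $M$, and their ranks add up to $\rank M$. Their elements take values in $\Lambda$. Hence $M^\pm/p$ are free $A$-submodules of $M'$.

\smallskip
\emph{Step 2: a submodule of the induced representation.}
Realize $\Ind(U/p)$ as the space of functions $\phi:K/I\to U/p$, with $(g\phi)(z)=g\phi(g^{-1}z)$. The induction of an $I$-submodule $W\subset U/p$ is cut out by the conditions $\phi(gI)\in gW$. We have $\Ind(U/p)=(\Ind\bar U)\otimes A$. By \eqref{action}, $1+\eps\xi$ acts on it as $1+\eps\partial(\xi)$, where $\partial(\xi)$ is applied to the values of a function.

Let $j\in J$ and let $y_j$ be the lowest vector of $\sigma_j$. On both $\sigma_j$ and $\bar U$, the unipotent elements of $\bar B$ act as truncated exponentials of multiples of $e$. Moreover $\sigma_j$ is free of rank one over $\FF_p[e]/(e^{p-2j})$ with generator $y_j$, and $e^{2n+1}=0$ on $\bar U$. So Frobenius reciprocity and evaluation at $y_j$ give isomorphisms
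\begin{equation}\label{frob}
\Hom_{\bar G}(\sigma_j,\Ind\bar U)\cong\Hom_{\bar B}(\sigma_j,\bar U)\cong\bar U_j .
\end{equation}
Thus the $\sigma_j$-isotypic part of the socle of $\Ind\bar U$ is $N_j=\sigma_j\otimes\bar U_j$. It lies in $\Ind\bar U_{\ge j}$.

The Casimir operator acts on $\sigma_j$ by $\omega_j=(4j^2-1)/2\ne0$. So the action map $\lieg\otimes\sigma_j\to\sigma_j$ has the $\bar G$-equivariant section
\[
s_j(y)=\omega_j^{-1}\bigl(e\otimes fy+f\otimes ey+\tfrac12h\otimes hy\bigr).
\]
Let $Q_j$ be the kernel of the action map. The module $\lieg\otimes\sigma_j$ embeds in $\lieg\otimes\Ind\chi^j$, which is filtered by $\Ind\chi^{j-1}$, $\Ind\chi^j$ and $\Ind\chi^{j+1}$. By \eqref{seq}, $\sigma_j$ occurs there once. So every constituent of $Q_j$ is $\sigma_{|j-1|}$, $\sigma_{j+1}$ or some $\tau_i$ with $i\le n+1$. Our assumption on $J$ gives $S_K(Q_j)_\gm=0$.

Now consider the $\bar G$-map
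\[
\lieg\otimes N_j=(s_j(\sigma_j)\oplus Q_j)\otimes\bar U_j\longrightarrow\Ind\bar U,\qquad
\xi\otimes\phi\mapsto\partial(\xi)\phi .
\]
Let $R_j$ be the image of the second summand. The first summand maps into $N_j$, by $s_j(y)\otimes u\mapsto y\otimes H_ju$ for some endomorphism $H_j$ of $\bar U_j$. We compute $H_j$ through \eqref{frob}. Since $fy_j=0$ and $hy_j=(2j+1)y_j$,
\[
H_ju=\omega_j^{-1}\bigl(\partial(f)eu+(j+\tfrac12)\partial(h)u\bigr)=\omega_j^{-1}D_ju .
\]
As $\xi\otimes y-s_j(\xi y)\in Q_j$, we obtain
\begin{equation}\label{key}
\partial(\xi)(y\otimes u)\equiv\xi y\otimes H_ju\pmod{R_j}.
\end{equation}

Put $N=\bigoplus_{j\in J}N_j$ and $R=\sum_{j\in J}R_j$. Then $S_K(R)_\gm=0$, which also forces $N\cap R=0$. The $A[K]$-submodule of $\Ind(U/p)$ generated by $N$ is
\[
E=(N\otimes A)\oplus\eps R ,
\]
and it is contained in $\Ind\Lambda'$. Hence $S_K(E)_\gm\subset M'$. By \eqref{length} the dimensions agree, so
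\[
M'=S_K(E)_\gm\cong S_K(E/\eps R)_\gm .
\]

\smallskip
\emph{Step 3: the action of $t$ on $M'$.}
By \eqref{key}, $E/\eps R$ is the sum over $j\in J$ of the modules $\sigma_j\otimes\bar U_j\otimes A$, on which $1+\eps\xi$ acts as $1+\eps\,\xi\otimes H_j$. The $j$th summand is therefore isomorphic to
\[
(\Sigma_j/p)\otimes_A(\bar U_j\otimes A),
\]
where the tensor product is formed by letting $\eps\in A$ act on $\bar U_j\otimes A$ as $\eps H_j$. The exact functor $S_K(\cdot)_\gm$ commutes with this tensor product, compatibly with $\TT$. The module $S_K(\Sigma_j/p)_\gm$ is free over $A$, and $t$ acts on it as $c_j\eps$ by Lemma \ref{ordinary}. We conclude that $M'$ is free over $A$, that
\[
M'/\eps M'=S_K(N)_\gm=\bigoplus_{j\in J}S_K(\sigma_j)_\gm\otimes\bar U_j ,
\]
and that $t$ acts on $M'$ as $\eps H$, where $H=\bigoplus_{j\in J}c_j\omega_j^{-1}(1\otimes D_j)$.

\smallskip
\emph{Step 4: counting.}
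Since $M^\pm/p$ is a free $A$-submodule of $M'$, its intersection with $\eps M'$ is $\eps(M^\pm/p)$. So $M^\pm/\varpi$ embeds in $M'/\eps M'$, we have $tM^\pm\subset\varpi M^\pm$, and $t/\varpi$ acts on $M^\pm/\varpi$ as the restriction of $H$.

Suppose that $\varphi^\pm\in M^\pm$ have the same image in $M/\varpi$. Then $\varphi^++\varphi^-=\mathbf w(\varphi^+-\varphi^-)$ takes values in $\varpi wU=\bigoplus_i\varpi^{1-i}U_i$. So the common image lies in $S_I(\bar U_{>0})_\gm$. This space contains $\bigoplus_{j\in J,\,j>0}S_K(N_j)_\gm$, and equals it by comparison of dimensions.

Let $\mathcal N$ be the generalized kernel of $H$. The number of non-unit eigenvalues of $t/\varpi$ on $M^+\oplus M^-$ is the sum of the dimensions of $\mathcal N\cap(M^\pm/\varpi)$. By Lemma \ref{gaudin} and the preceding paragraph, this is at most
\[
\dim\mathcal N+\dim\bigl(\mathcal N\cap(M^+/\varpi)\cap(M^-/\varpi)\bigr)
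\le r_0+2\sum_{j>0\text{ even}}r_j .
\]
Subtracting from \eqref{rankM}, we find at least $\sum\nu_jr_j$ unit eigenvalues of $t/\varpi$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ram}]
Let $\Mcal$ be the set of homomorphisms $\TT\to\overline\FF_p$ whose kernel is not generic. Then $\#\Mcal\le\sum_j\dim S_K(\tau_j)\ll p^{3/2}$. For non-generic $\gm$, \eqref{seq} shows that $\rank S_I(U)_\gm$ is at least the right-hand side of \eqref{rankM}, hence at least $\sum\nu_jr_j(\gm)$. Representations outside $\Pi_k(p)$ contribute $O(p^{3/2})$ to these ranks in total. By Proposition \ref{block} and \eqref{dims}, the number of $\pi$ in question is therefore at least
\[
\sum_{j=0}^n\nu_j\dim S_K(\sigma_j)+O(p^{3/2})=n(n-1)p\mu+O(p^{3/2}).
\]
Since $\kappa_k=n(n-1)/(n+1)^2$, the theorem follows from \eqref{dims}.
\end{proof}

\section{Application of ramification to the growth of Hecke fields}\label{sec3}

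We use three standard facts on $\pi\in\Pi_k(p)$.
\begin{itemize}
\item The numbers $a_\gq(\pi)=\nr(\gq)^{(k-1)/2}\lambda_\gq(\pi)$ are algebraic integers (\cite[Proposition 2.2]{Shimura}; see \cite[Theorem 1.1]{SS} for arbitrary weights).
\item The group $\operatorname{Aut}(\CC)$ permutes $\Pi_k(p)$, with $a_\gq(\pi^\sigma)=a_\gq(\pi)^\sigma$ \cite{Shimura}. So the members of the orbit of $\pi$ correspond to the embeddings of $\QQ(\pi)$.
\item We have $\lambda_\gq(\pi)\in[-2,2]$ \cite{Blasius}.
\end{itemize}

\subsection{Hecke eigenvalues at small primes}

Put $\delta=10^{-4}$. For a large real number $Z$, put
\[
X=(\log Z)^{1/\delta},\qquad Y=X^{1-2\delta}.
\]
Let $F'$ be a number field of degree at most $2$, and let $r\le4$. Let $\mathfrak F_r(Q)$ be the set of unitary cuspidal representations of $\GL_r(\Ade_{F'})$ with central character trivial on the positive reals and with analytic conductor at most $Q$. The analytic conductor includes the $r$th power of the discriminant of $F'$. Thorner and Zaman \cite[Theorem 1.1 and the following remarks]{TZ} give $\#\mathfrak F_r(Q)\ll_\epsilon Q^{2r+\epsilon}$ and
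\begin{multline}\label{sieve}
\sum_{\Theta\in\mathfrak F_r(Q)}\Bigl|\sum_{\nr(\gn)\le x}\lambda_\gn(\Theta)\beta(\gn)\Bigr|^2\\
\ll_\epsilon(xQ)^\epsilon\bigl(x+Q^{r^2+r}\#\mathfrak F_r(Q)\bigr)\sum_{\nr(\gn)\le x}|\beta(\gn)|^2 .
\end{multline}
Here $\beta$ is arbitrary, the $\lambda_\gn(\Theta)$ are the coefficients of $L(s,\Theta)$, and the inner sum is over $\gn$ prime to the conductor of $\Theta$. The implied constants do not depend on $F'$.

\begin{lem}\label{few}
Let $P$ be a set of at most $X$ primes of $F'$, each of norm at most $X$. For large $Z$, there are at most $Z^{1/2}$ representations $\Theta\in\mathfrak F_r(Z^{10})$ that are unramified on $P$, satisfy $\lambda_\gq(\Theta)\in[-4,4]$ for $\gq\in P$, and have $|\sum_{\gq\in P}\lambda_\gq(\Theta)|>Y$.
\end{lem}

\begin{proof}
Let $s$ be the least integer with $X^s\ge Z^{300}$. Then $s\le\log Z=X^\delta$. Fix $\Theta$ as in the statement. Let $E_i$ and $P_i$ be the elementary symmetric functions and the power sums of the numbers $\pm\lambda_\gq(\Theta)$, $\gq\in P$, with the common sign chosen so that $P_1>Y$.

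We claim that $E_i\ge(Y/2s)E_{i-1}>0$ for $1\le i\le s$. Indeed, Newton's identity reads $iE_i=\sum_{l=1}^i(-1)^{l-1}P_lE_{i-l}$, and $|P_l|\le4^lX$. By induction,
\begin{align*}
iE_i&\ge E_{i-1}\Bigl(Y-4X\sum_{l\ge2}(8s/Y)^{l-1}\Bigr)\\
&\ge E_{i-1}(Y-64Xs/Y)\ge\tfrac12YE_{i-1}.
\end{align*}
Thus $E_s\ge(Y/2s)^s$.

Apply \eqref{sieve} with $x=X^s$, taking for $\beta$ the indicator function of the products of $s$ distinct primes of $P$. The inner sum is $\pm E_s$, and the right-hand side is $\ll X^{(2+\delta)s}$. So the number of $\Theta$ is
\[
\ll X^{(2+\delta)s}(2s/Y)^{2s}\le(4X^{7\delta})^s\le(XZ^{300})^{8\delta}\ll Z^{1/4}. \qedhere
\]
\end{proof}

From now on $Z$ is the least power of $2$ with $Z\ge p$. Let $\chi_F$ be the quadratic Dirichlet character attached to $F$. We define $\Ecal$ to be the set of primes $p\equiv1\pmod4$ for which
\[
\Bigl|\sum_{q\le X,\ q\text{ prime}}\chi_F(q)\Bigr|>Y .
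\]
By Lemma \ref{few} with $F'=\QQ$ and $r=1$, the set $\Ecal$ has $O(x^{1/2})$ elements up to $x$. If $L(s,\chi_F)$ has no zeros in $\operatorname{Re}(s)>7/8$, the explicit formula bounds the sum by $O(X^{7/8}(\log pX)^2)=O(X^{7/8+2\delta})$. This proves the assertions on $\Ecal$ in Theorem \ref{main}.

Assume $p\notin\Ecal$, and let $P$ be the set of primes of $F$ above the split primes $q\le X$. Then $X^{1-\delta}+Y\le\#P\le X$. Call $\pi\in\Pi_k(p)$ \emph{separated} if
\[
\sum_{\gq\in P}\lambda_\gq(\pi)^2\ge X^{1-\delta}
\quad\text{and}\quad
\Bigl|\sum_{\gq\in P}\lambda_\gq(\pi)\lambda_\gq(\pi')\Bigr|\le Y
\]
for all $\pi'\in\Pi_k(p)$ other than $\pi$.

\begin{lem}\label{separated}
All but $O(p^{1/2})$ elements of $\Pi_k(p)$ are separated.
\end{lem}

\begin{proof}
Suppose that $\pi'\cong\pi\otimes\theta$ with $\pi,\pi'\in\Pi_k(p)$. Then $\theta^2=1$, and $\theta$ is unramified at every finite place. The narrow class number of $F$ is odd, so $\theta=1$. Thus no element of $\Pi_k(p)$ is dihedral, and no two are twists of each other.

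It follows that $\Ad\pi$ is cuspidal on $\GL_3$ \cite{GJ} and determines $\pi$ \cite[Theorem 4.1.2]{Ram}. Likewise, for $\pi\ne\pi'$, the product $\pi\boxtimes\pi'$ is cuspidal on $\GL_4$ \cite[Theorem M]{Ram}. The exterior squares of its Satake parameters are the Satake parameters of $\Ad\pi\boxplus\Ad\pi'$. So $\pi\boxtimes\pi'$ determines $\{\pi,\pi'\}$ by strong multiplicity one \cite{JS}.

All these representations have analytic conductor $\ll p^6$. We have $\lambda_\gq(\Ad\pi)=\lambda_\gq(\pi)^2-1$ and $\lambda_\gq(\pi\boxtimes\pi')=\lambda_\gq(\pi)\lambda_\gq(\pi')$. The assertion now follows from Lemma \ref{few} with $F'=F$ and $r=3,4$.
\end{proof}

\subsection{Discriminants and congruences}

\begin{lem}\label{det}
Let $\Scal\subset\Pi_k(p)$ be a Galois stable set of $d\geq1$ separated representations. There are monomials $\Phi_1,\dots,\Phi_d$ in the functions $a_\gq$, $\gq\in P$, such that $\Delta=\det(\Phi_i(\pi))_{\pi\in\Scal,\,1\le i\le d}$ satisfies
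\[
\Delta^2\in\ZZ,\qquad 0<\Delta^2\le\bigl(X^kd^{\,1+k/\delta}\bigr)^d .
\]
\end{lem}

\begin{proof}
Scale the vectors $(\lambda_\gq(\pi))_{\gq\in P}$, $\pi\in\Scal$, to have length one. Their mutual inner products are then at most $X^{-\delta}$ in absolute value. Let $m\ge0$ be the least integer with $X^{\delta m}\ge d$, so that $X^m\le Xd^{1/\delta}$. The Gram matrix of the $m$th tensor powers of these vectors has diagonal entries $1$, and its other entries are at most $1/d$ in absolute value. It is therefore invertible. Hence there are $d$ monomials of degree $m$ with $\Delta\ne0$.

The entries $\Phi_i(\pi)$ are real algebraic integers, and Galois conjugation permutes the rows. So $\Delta^2$ is a positive integer. Finally $|a_\gq(\pi)|\le X^{k/2}$, and Hadamard's inequality gives $\Delta^2\le(dX^{km})^d$.
\end{proof}

\begin{prop}\label{fewram}
Let $c>0$, and let $\Scal$ be a single Galois orbit of $d\le p^c$ separated representations. At most $(2c(1+k/\delta)+o(1))\,d$ members of $\Scal$ have ramified coefficients. The $o(1)$ is uniform in $\Scal$ as $p\to\infty$.
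\end{prop}

\begin{proof}
Let $\pi\in\Scal$. The integer $\Delta^2$ of Lemma \ref{det} is the discriminant of $d$ integers of $\QQ(\pi)$. So it is a non-zero multiple of $\disc\QQ(\pi)$. As $X=p^{o(1)}$,
\[
v_p(\disc\QQ(\pi))\le\bigl(c(1+k/\delta)+o(1)\bigr)d .
\]
A prime of $\QQ(\pi)$ above $p$, with ramification index $e\ge2$ and residue degree $f$, accounts for $ef$ members of $\Scal$ with ramified coefficients. It contributes at least $(e-1)f\ge ef/2$ to the left-hand side.
\end{proof}

\begin{prop}\label{cluster}
Let $\Scal$ be a Galois stable set of separated representations, and let $\Mcal$ be a set of $O(p^{3/2})$ residual systems. The number of $\pi\in\Scal$ that have unramified coefficients and residual system in $\Mcal$ is $o(\#\Pi_k(p))$.
\end{prop}

\begin{proof}
Take $\Delta$ as in Lemma \ref{det}. Since $\#\Scal\ll p^{5/2}$, we have $v_p(\Delta)\ll\#\Scal$. Put $b=\lfloor\log\log p\rfloor$ and $B=(X+1)^b=p^{o(1)}$. There are at most $B$ monomials of degree less than $b$ in $\#P$ variables.

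For $\mathfrak s\in\Mcal$, let $d_{\mathfrak s}$ be the number of $\pi\in\Scal$ with unramified coefficients and residual system $\mathfrak s$. For these $\pi$, the points $(a_\gq(\pi))_{\gq\in P}$ have coordinates in the Witt ring $W(\overline\FF_p)$ and are congruent to each other modulo $p$. Expand the $\Phi_i$ around one of these points. Modulo $p^b$, the corresponding $d_{\mathfrak s}$ rows are then $W(\overline\FF_p)$-linear combinations of at most $B$ fixed vectors. After invertible row operations, all but at most $B$ of them become divisible by $p^b$.

Doing this for each $\mathfrak s$ gives $v_p(\Delta)\ge b\sum_{\mathfrak s}(d_{\mathfrak s}-B)$. Hence
\[
\sum_{\mathfrak s\in\Mcal}d_{\mathfrak s}\ll\frac{\#\Scal}{b}+p^{3/2+o(1)}=o(\#\Pi_k(p)). \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We may assume $c\le1$, since otherwise the asserted bound is negative. Let $\Scal$ be the union of the Galois orbits in $\Pi_k(p)$ that have at most $p^c$ members, all of them separated. By Lemma \ref{separated}, only $O(p^{1/2+c})=o(\#\Pi_k(p))$ representations outside $\Scal$ have $[\QQ(\pi):\QQ]\le p^c$.

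Let $\mathcal R$ be the set of $\pi$ counted in Theorem \ref{ram}, so that $\#\mathcal R\ge(\kappa_k+o(1))\#\Pi_k(p)$. Apply Proposition \ref{fewram} to each orbit in $\Scal$, and Proposition \ref{cluster} to $\Scal$ itself. This gives
\[
\#(\mathcal R\cap\Scal)\le\bigl(2c(1+k/\delta)+o(1)\bigr)\#\Pi_k(p).
\]
We have $2(1+k/\delta)\le3\cdot10^4k$. So at least $(\kappa_k-3\cdot10^4kc+o(1))\#\Pi_k(p)$ representations lie outside $\Scal$. All but $o(\#\Pi_k(p))$ of them have $[\QQ(\pi):\QQ]>p^c$. \qed

\begin{rem}\label{limits}
The argument of \S\ref{sec2} needs the level to be ramified over $\QQ$, since otherwise $\Ocal/p$ has no nilpotent element. It also needs $k\ge4$, since $\partial=0$ in weight $2$. It therefore says nothing about $J_0(N)$, or about Serre's conjectured power saving for the number of forms of bounded degree (see \cite{SZ}). The loss $1-\kappa_k$ comes from the kernels in Lemma \ref{gaudin} and from the vanishing of $c_1$. We do not prove that the proportion in Theorem \ref{main} is $1$ for fixed $k$.
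\end{rem}

\end{document}
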